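\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diam}{diam}

\title{Cardy's formula on periodic triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that critical site-percolation on every doubly periodic triangulation of the plane satisfies Cardy's formula, up to a real-linear change of coordinates. No symmetry, subdivision or box-crossing hypothesis is needed. For Beffara's mesoscopic triangulations we identify the limiting coordinate with no constraint between the two scales. We also prove Russo--Seymour--Welsh estimates on all triangulations with bounded geometry.
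\end{abstract}

\maketitle

\section*{Introduction}

A lattice model at its critical point is expected to lose, at large scales, almost all memory of the lattice. For planar percolation the prediction is very precise: crossing probabilities should converge to explicit conformal invariants, and the lattice should only enter through a linear change of coordinates. We prove this prediction for site-percolation on periodic triangulations.

\subsection{Percolation}
A \emph{triangulation of the plane} is a locally finite edge-to-edge tiling by straight triangles. It is \emph{periodic} if it is invariant under two independent translations. \emph{Percolation} colors the vertices black or white, independently and with probability $1/2$.

A \emph{polygon} is the closed region bounded by a simple cycle of the triangulation. If $a,b,c,d$ are boundary vertices of a polygon, in positive order, then exactly one of the following holds: a black path in the polygon joins the closed arcs $[ab]$ and $[cd]$, or a white path joins $[bc]$ and $[da]$. We call this \emph{duality}, and we write $[ab]\leftrightarrow[cd]$ for the first event.

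\subsection{Cardy's formula}
Let $\Omega$ be a bounded Jordan domain with boundary points $a,b,c,d$ in positive order, and let $\tau=e^{2\pi i/3}$. Let $h$ map $\Omega$ conformally onto the triangle $(1,\tau,\tau^2)$, sending $a,b,c$ to these vertices. Cardy's prediction \cite{Cardy}, in Carleson's form, is the number
\[
 \mathfrak f(\Omega,a,b,c,d)=\frac{h(d)-\tau^2}{1-\tau^2}.
\]
Consider a sequence of triangulations with mesh going to $0$, and an orientation-preserving real-linear isomorphism $\varphi$ of $\C$. We say that the sequence \emph{satisfies Cardy's formula in the coordinate $\varphi$} if
\[
 \PP\big([a_nb_n]\leftrightarrow[c_nd_n]\text{ in }D_n\big)\longrightarrow
 \mathfrak f\big(\varphi(\Omega),\varphi(a),\varphi(b),\varphi(c),\varphi(d)\big)
\]
for every $(\Omega,a,b,c,d)$ and all marked polygons $D_n$ that approximate it. Here approximation means that the boundaries converge uniformly as parametrized curves, and that the marked vertices converge. Smirnov \cite{Smirnov} proved that this holds for the equilateral triangular lattice, with $\varphi$ the identity.

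\subsection{Universality}
Beffara \cite{Bef08} examined the obstacles to extending Smirnov's theorem to other periodic triangulations. In \cite{Bef13} he obtained a partial result for the \emph{mesoscopic} lattices $\T_{\delta,N}$, which are obtained by scaling a periodic triangulation $\T$ by $\delta$ and cutting each face into $N^2$ similar triangles. He showed that they satisfy Cardy's formula in a coordinate $\varphi_\infty$, under two hypotheses: $N>\delta^{-c}$ for a suitable constant $c$, and uniform Russo--Seymour--Welsh (RSW) estimates. The case of bounded $N$ was left open. So were the RSW estimates, whose usual proofs rely on symmetries of the lattice (see \cite{KST}, and \cite{BR} for a weaker crossing lemma under less symmetry).

A recent preprint of OpenAI \cite{OAI} proves Cardy's formula for annealed Poisson--Voronoi percolation, a rotation-invariant model for which RSW estimates were already known. It also refers to a companion result for bond percolation on $\Z^2$. Feng \cite{Feng} outlines a related strategy for the high-temperature Ising model. We know of no earlier proof for general periodic triangulations.

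\subsection{Statement of the results}

\begin{theorem}\label{thm:main}
Let $\T$ be a periodic triangulation of the plane. There is a unique orientation-preserving real-linear isomorphism $\varphi_\T$, with $\varphi_\T(1)=1$, such that $\delta\T$ satisfies Cardy's formula in the coordinate $\varphi_\T$ as $\delta\to0$.
\end{theorem}

This applies to $\T_{\delta,N}$ for every fixed $N\ge1$. The next statement covers the remaining regimes. The map $\varphi_\infty$, recalled in Section~\ref{sec:meso}, comes from making all the faces of $\T$ equilateral.

\begin{theorem}\label{thm:meso}
Let $\T$ be a periodic triangulation. If $\delta\to0$ and $N\to\infty$ in any manner, then $\T_{\delta,N}$ satisfies Cardy's formula in the coordinate $\varphi_\infty$. Moreover, $\varphi_{\T_{1,N}}\to\varphi_\infty$ as $N\to\infty$.
\end{theorem}

A triangulation, periodic or not, is \emph{$\kappa$-regular with mesh $r$} if every face has diameter at most $r$ and contains a disk of radius $r/\kappa$. The lattices $\T_{\delta,N}$ are $\kappa$-regular with $\kappa$ depending only on $\T$, so the following result proves the assumption of \cite{Bef13}.

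\begin{theorem}\label{thm:rsw}
For all $\kappa,\lambda\ge1$ there are $c,C>0$ such that, in any $\kappa$-regular triangulation with mesh $r$, any rectangle with sides $w\ge Cr$ and $\lambda w$ is crossed lengthwise by a black path with probability in $[c,1-c]$.
\end{theorem}

Our starting point is an exact orthogonality identity for certain circuits, called \emph{rims}. It was discovered in \cite{OAI}, and its proof uses the disorder configurations of Khristoforov and Smirnov \cite{KS}. We also take from \cite{OAI} the closing of a polygon by three vertices, the observation that sums along large closed rims are small, and the general aim of averaging the lattice distortion along rims. We reprove everything that we use from these papers.

The rest of the argument is different. We deduce RSW estimates from the identity. Then, where \cite{OAI} glues open arcs of rims into closed ones, we prove a conservation law on a cylinder. This law selects the coordinate $\varphi_\T$ with no help from symmetry.

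\subsection{Plan of the article}
Section~\ref{sec:rims} contains the exact identities. Section~\ref{sec:rsw} proves Theorem~\ref{thm:rsw} and reduces Cardy's formula to the vanishing of contour integrals. Section~\ref{sec:meso} treats the mesoscopic case, which is then short, and Section~\ref{sec:per} proves Theorem~\ref{thm:main}. Section~\ref{sec:rem} gathers a few remarks, and an appendix contains a four-arm estimate. We use the Harris and BK inequalities and extremal crossings freely; see \cite{Grimmett,Kesten}.

\section{Exact identities on triangulated spheres}\label{sec:rims}

\subsection{Rims}
Let $\Sigma$ be a finite simple triangulation of the oriented sphere, and let $\Gamma$ be its dual graph. The dual edges that separate the two colors form a uniform even subgraph of $\Gamma$. This subgraph is a union of disjoint cycles, which we call \emph{loops}.

A \emph{circuit} is an oriented simple cycle of $\Sigma$, or one edge traveled back and forth. In the second case the right side of the circuit is the whole complement of the edge. A \emph{bypass} of a black circuit $P$ is a black path, possibly a single edge, that joins two distinct vertices of $P$ and otherwise lies strictly on its right. A \emph{black rim} is a black circuit that has no bypass and has at least one vertex strictly on its right. White rims are defined in the same way.

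The \emph{apex} of an oriented edge is the third vertex of the triangle on its right. A monochromatic oriented edge is \emph{exposed} if its apex has the other color.

\begin{lemma}[\cite{OAI}]\label{lem:rims}
The edges of a rim are exposed, and each exposed edge belongs to exactly one rim. The triangles to the right of the edges of a rim $P$ lie on one loop $L$; in particular the apexes of $P$ lie in one cluster. The left side of $P$ corresponds to a connected component of the topological graph $\Gamma\setminus L$. This is a bijection between rims and pairs formed by a loop and a component of its complement.
\end{lemma}

\begin{proof}
Decompose the black subgraph into blocks, \emph{i.e.} bridges and maximal $2$-connected subgraphs. By maximality, a face of a block contains no bypass of its boundary. Conversely, a black circuit with no bypass bounds a face of its block. So the black rims are the boundaries of those faces of blocks that contain a vertex. An exposed edge lies in one block and has such a face on its right. A black apex over an edge of a black rim would create a bypass. This proves the first sentence.

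Let $K$ be the cluster of $P$. Each part of $K$ on the right of $P$ is attached to $P$ at a single vertex, so all the edges of $P$ border the same face of the connected plane graph $K$. Following the boundary of that face from the inside traces a loop $L$, which stays on the right of $P$ and visits every triangle adjacent to $P$ on that side. The triangles on the left of $P$ are connected in $\Gamma$, and each dual edge leaving them ends on $L$. With these dual edges, they form a component of $\Gamma\setminus L$. (For a doubled edge, the component is one open dual edge.) Finally, any component of the complement of a loop contains the unused dual edge at some vertex of that loop. This edge crosses an exposed edge, which identifies the rim.
\end{proof}

\subsection{Orthogonality}
Label the vertices of each triangle $t$ as $v_0,v_1,v_2$ in positive order, and let $m_j$ be the side opposite to $v_j$. For an edge $m$ and a rim $P$, let $\chi_m(P)$ be the indicator that $m$ is on $P$ or on its left, and put
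\[
 Z_t(P)=\sum_{j=0}^2\tau^j\chi_{m_j}(P).
\]
Thus $Z_t(P)=\tau^j$ if $m_j$ is an edge of $P$ with $t$ on its right, and $Z_t(P)=0$ if $P$ has no such edge. For functions of a rim, set $\langle U,V\rangle=\E\sum_P U(P)\overline{V(P)}$, where the sum is over the rims of both colors.

\begin{proposition}[\cite{OAI}]\label{prop:orth}
For all triangles $t,u$, we have $\langle Z_t,Z_u\rangle=\frac34\one_{t=u}$.
\end{proposition}

\begin{proof}
The case $t=u$ holds because $t$ is bichromatic with probability $3/4$. Let $t\ne u$. Mark points $x_j$ on the three dual edges at $t$, close to $t$, and similarly points $y_k$ at $u$. This cuts out two disjoint three-pointed stars.

Consider a uniform subgraph of the subdivided graph $\Gamma$ whose odd vertices are exactly $x_j$ and $y_k$. It consists of one path and some number $N_{jk}$ of cycles. A given cycle $L$ can be one of them only if $x_j$ and $y_k$ lie in the same component of $\Gamma\setminus L$. In that case, toggling a path from $x_j$ to $y_k$ in this component shows that $L$ has the same probability as in the uniform even subgraph. By Lemma~\ref{lem:rims},
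\[
 \langle Z_t,Z_u\rangle=\sum_{j,k}\tau^{j-k}\,\E N_{jk}.
\]

Fix the subgraph outside the two stars. It reaches each star at one or three of its tips, and it has exactly one completion for each pair $(j,k)$. If some star is reached at a single tip, then $N_{jk}$ does not depend on the corresponding index. Otherwise, either one or three paths join the two stars. With one path, $N_{jk}=N+\one_{j=j_0}+\one_{k=k_0}$. Three paths reverse the cyclic order, by planarity, so that $N_{jk}=N+\one_{j+k\equiv j_0\ (\mathrm{mod}\ 3)}$. In all cases $\sum_{j,k}\tau^{j-k}N_{jk}=0$.
\end{proof}

\subsection{The observable}
Let $D$ be a polygon with boundary vertices $a_0,a_1,a_2$ in positive order, and let $\partial_k=[a_{k+1}a_{k+2}]$, with indices modulo $3$. Add three vertices $A_0,A_1,A_2$, joined to each other, and join $A_k$ to all the vertices of $\partial_k$ by edges called \emph{spokes}. This gives a triangulation $\widehat D$ of the sphere. Its outer face $A_0A_1A_2$ is denoted by $\infty$, and we label it so that $v_j=A_{-j}$. Define
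\[
 H(m)=4\langle\chi_m,Z_\infty\rangle=H_0(m)+\tau H_1(m)+\tau^2H_2(m).
\]
Here $H_k(m)$ is the probability, given that $A_k$ is white and the other two are black, that some simple black path from $A_{k+1}$ to $A_{k+2}$ contains $m$ or separates it from $A_k$. This is Smirnov's observable.

On the spoke $A_{k+1}v$ we have
\begin{equation}\label{eq:bv}
 H_{k+1}=0,\qquad H_k=\PP\big([a_{k+2}v]\leftrightarrow[a_ka_{k+1}]\big),\qquad H_{k+2}=1-H_k,
\end{equation}
where the last equality follows from duality.

Let $t\ne\infty$ and $\nabla H(t)=\sum_j\tau^{-j}H(m_j)$. Proposition~\ref{prop:orth} gives $\sum_j\tau^jH(m_j)=0$, so that
\begin{equation}\label{eq:grad}
 H(m_j)=\mathrm{const}+\tfrac13\tau^j\nabla H(t),\qquad \nabla H(t)=4\langle\overline{Z_t},Z_\infty\rangle .
\end{equation}
The functions $\overline{Z_t}$ are also orthogonal. Bessel's inequality therefore gives an \emph{energy bound}, valid for every marked polygon:
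\begin{equation}\label{eq:energy}
 \sum_{t\ne\infty}|\nabla H(t)|^2\le9 .
\end{equation}

Finally, for a complex function $\phi$ on vertices, let $q_t(\phi)=\phi(v_0)+\tau\phi(v_1)+\tau^2\phi(v_2)$. For a union $U$ of triangles of $D$, let $\oint_{\partial U}H\,d\phi$ be the sum, over the positively oriented boundary edges of $U$, of $H$ times the increment of $\phi$. Summing \eqref{eq:grad} over triangles gives
\begin{equation}\label{eq:contour}
 \oint_{\partial U}H\,d\phi=\frac i{\sqrt3}\sum_{t\subset U}q_t(\phi)\,\nabla H(t).
\end{equation}

\section{RSW estimates and compactness}\label{sec:rsw}

In this section the triangulation is $\kappa$-regular with mesh $r$, and constants may depend on $\kappa$.

\subsection{Easy crossings}

\begin{lemma}\label{lem:easy}
Let $I,I'$ be disjoint closed boundary arcs of a polygon $D$. Let $x\in\C$, $s\ge r$ and $M>1$. Assume that for almost every $\rho\in[s,Ms]$, an arc of the circle $|z-x|=\rho$ joins $I$ to $I'$ in $D$. Then $\PP(I\leftrightarrow I')\ge1-C/\sqrt{\log M}$.
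\end{lemma}

\begin{proof}
Write $I=[bc]$ and $I'=[da]$, and let $p=\PP([ab]\leftrightarrow[cd])=1-\PP(I\leftrightarrow I')$. Build $H$ from $(a_0,a_1,a_2)=(a,b,c)$. By \eqref{eq:bv}, $\operatorname{Re}H=-\frac12$ on the spokes from $A_0$ to $I$, while $\operatorname{Re}H\ge-\frac12+\frac32p$ on the spokes from $A_1$ to $I'$.

The arc of radius $\rho$ crosses a connected set of at most $C\rho/r$ triangles. Add to it the exterior triangle at each end, and call the result $J_\rho$. By \eqref{eq:grad} and the Cauchy--Schwarz inequality,
\[
 p^2\,\frac r\rho\le C\sum_{t\in J_\rho}|\nabla H(t)|^2 .
\]
A given triangle belongs to $J_\rho$ for a set of radii of measure at most $r$. Integrating over $\rho$ and using \eqref{eq:energy}, we get $p^2\log M\le C$.
\end{proof}

\subsection{Hard crossings}

\begin{proof}[Proof of Theorem~\ref{thm:rsw}]
It is enough to prove the lower bound, since a white crossing in the short direction prevents a black lengthwise crossing. Choose coordinates in which the rectangle is $[0,\lambda w]\times[-w/2,w/2]$. After an arbitrarily small shift, we may assume that the real axis contains no vertex. Fix $M$ such that the bound in Lemma~\ref{lem:easy} is at least $1/2$, and let $s=w/(8M)$. We take $w/r$ large enough that $s\ge10r$.

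Let $D_0$ be a polygon within $O(r)$ of $[-w,(\lambda+1)w]\times[-w/3,w/3]$, and let $\gamma_0$ be its left side. We construct simple paths $\gamma_k$ from the top side to the bottom side of $D_0$, with two properties:
\begin{itemize}
\item each vertex of $\gamma_k\setminus\gamma_0$ is joined to a neighbor of $\gamma_0$ by a black path in $D_0$;
\item no vertex strictly to the right of $\gamma_k$ has been examined.
\end{itemize}
We stop as soon as $\gamma_k$ reaches abscissa $\lambda w$, since the rectangle is then crossed.

Suppose that this has not happened, and let $x_k$ be the rightmost intersection of $\gamma_k$ with the real axis. From the polygon on the right of $\gamma_k$, remove the triangles crossed by $[x_k,x_k+s]$, and keep the component $D'$ adjacent to the right side of $D_0$. This is a polygon. Its boundary consists of an initial part $I$ of $\gamma_k$, an arc $J$ along the removed triangles, a final part $I'$ of $\gamma_k$, and an arc of $\partial D_0$. The real axis contains a crosscut of $D'$, from $J$ to the right side, which separates $I$ from $I'$.

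Let $\rho\in[2s,2Ms]$. Starting at $x_k+\rho$, follow the circle of center $x_k$ in both directions until it hits $\partial D'$. It cannot hit $J$ or the top, bottom and right sides, and it meets the crosscut only once. So this arc joins $I$ to $I'$. By Lemma~\ref{lem:easy}, with conditional probability at least $1/2$, some path in $D'$ from $I$ to $I'$ is black except possibly at its endpoints.

Take the path of this kind closest to $J$. It is determined by its own vertices and those between it and $J$. Complete it by pieces of $I$ and $I'$, and let $\gamma_{k+1}$ be a minimal subpath from top to bottom. Both properties are preserved, and $x_{k+1}\ge x_k+s$. The number of steps is bounded in terms of $\lambda$ and $M$, which proves the theorem.
\end{proof}

Let $\Lambda_s(x)=x+[-s,s]^2$. We record three consequences, valid for $s\ge s_0:=Cr$. The first two are standard.
\begin{itemize}
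\item[(R1)] The annulus $\Lambda_{2s}(x)\setminus\Lambda_s(x)$ contains a black circuit around $x$ with probability at least $c$. Hence a monochromatic path crosses $\Lambda_S(x)\setminus\Lambda_s(x)$ with probability at most $C(s/S)^\eta$, for some $\eta\in(0,1)$, and all clusters are finite.
\item[(R2)] With probability at least $c(A)>0$, the square $\Lambda_{As}(x)$ contains no black path of diameter $s$ or more.
\item[(R3)] The number of black rims that cross $\Lambda_{2s}(x)\setminus\Lambda_s(x)$ has all its moments bounded uniformly in $s$, whatever the graph and the colors are outside this annulus.
\end{itemize}
For (R3), note that a vertex lies on at most as many rims as it has neighbors. By Menger's theorem, the number of crossing rims is thus at most a constant times the maximal number of disjoint black crossings. The latter has a geometric tail, by (R1) and the BK inequality.

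\subsection{Identification of the limit}
Consider $\kappa$-regular triangulations with mesh going to $0$, and polygons $D_n$ that approximate $(\Omega,a_0,a_1,a_2)$. We locate each spoke at its endpoint in $D_n$.

\begin{proposition}\label{prop:ident}
Every subsequence of the observables has a further subsequence that converges uniformly to a continuous function $h$ on $\overline\Omega$. Suppose that $\varphi:\C\to\C$ is a nonzero real-linear map, and that
\begin{equation}\label{eq:morera}
 \oint_{\partial U}h\,d\varphi=0
\end{equation}
for all $\Omega$, all such limits $h$, and all Euclidean convex polygons $U\Subset\Omega$. Then $\varphi$ is an orientation-preserving isomorphism, and the triangulations satisfy Cardy's formula in the coordinate $\varphi$.
\end{proposition}

\begin{proof}
Since $\partial D_n$ converges uniformly to a Jordan curve, two nearby edges $m,m'$ are joined by a chain of triangles of small diameter. At most one rim $P$ has $Z_\infty(P)\ne0$. If $\chi_m(P)\neq\chi_{m'}(P)$, then some triangle of the chain is adjacent to $P$ on its right. By Lemma~\ref{lem:rims}, that triangle is joined to each of the three arcs $\partial_k$ by a monochromatic path. One of these arcs is at a distance bounded below, so (R1) gives asymptotic equicontinuity, and hence the first claim.

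By \eqref{eq:bv}, $h$ maps $\partial_k$ into the side $[\tau^{k+1},\tau^{k+2}]$. So $h(\partial\Omega)$ winds once around the interior points of the triangle, and does not wind around the exterior points.

Take $\Omega$ to be a disk. If $\varphi$ had rank one, then by \eqref{eq:morera} $h$ would be constant on the level lines of $\varphi$, and its winding number would vanish. So $\varphi$ is invertible, and $h\circ\varphi^{-1}$ is holomorphic by Morera's theorem. If $\varphi$ reversed orientation, this function would have winding number $-1$, which is impossible.

For general $\Omega$, the argument principle now shows that $h\circ\varphi^{-1}$ is the conformal map onto the triangle. Cardy's formula is \eqref{eq:bv} at the fourth marked point.
\end{proof}

We will check \eqref{eq:morera} through \eqref{eq:contour}, applied to the union $U_n$ of the triangles contained in $U$. The boundary of $U_n$ has bounded length. So if $\phi_n$ are uniformly Lipschitz functions converging locally uniformly to $\varphi$, then along the subsequence
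\begin{equation}\label{eq:riemann}
 \oint_{\partial U_n}H\,d\phi_n\longrightarrow\oint_{\partial U}h\,d\varphi .
\end{equation}
Indeed, one can approximate $h$ uniformly by smooth functions and sum by parts.

\section{Mesoscopic triangulations}\label{sec:meso}

Let $\T$ be periodic. Following \cite{Bef13}, define $\mu$ on each face $f$ by $\mu=-q_f(z)/q_f(\bar z)$. This is the Beltrami coefficient of the orientation-preserving affine maps that make $f$ equilateral. By the measurable Riemann mapping theorem \cite{Ahlfors}, there is a quasi-conformal homeomorphism $\Phi\in W^{1,2}_{\mathrm{loc}}$ of $\C$ with $\partial_{\bar z}\Phi=\mu\,\partial_z\Phi$, unique up to a complex affine map. It conjugates the periods of $\T$ to translations. Hence $\Phi$ is the sum of a periodic function and a real-linear isomorphism $\varphi_\infty$, and we normalize it so that $\varphi_\infty(1)=1$.

\begin{proof}[Proof of Theorem~\ref{thm:meso}]
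Fix $\varepsilon>0$. Mollifying $\Phi$ gives a smooth function $\phi$, with $\phi-\varphi_\infty$ periodic, such that $\int|\partial_{\bar z}\phi-\mu\,\partial_z\phi|^2\le\varepsilon^2$ over one period. If $t$ is a face of $\T_{1,N}$ contained in the face $f$ of $\T$, then Taylor's formula gives
\[
 |q_t(\phi)|=N^{-1}|q_f(\bar z)|\,|\partial_{\bar z}\phi-\mu\,\partial_z\phi|+O_\phi(N^{-2}),
\]
with the derivatives taken at any point of $t$. So for large $N$, the sum of $|q_t(\phi)|^2$ over one period is at most $C\varepsilon^2$.

The functions $\phi_\delta(z)=\delta\phi(z/\delta)$ are uniformly Lipschitz and converge to $\varphi_\infty$. On $\T_{\delta,N}$, the sum of $|q_t(\phi_\delta)|^2$ over the triangles in $U$ is at most $C_U\varepsilon^2$. By \eqref{eq:contour}, \eqref{eq:energy} and \eqref{eq:riemann}, every limit $h$ satisfies $|\oint_{\partial U}h\,d\varphi_\infty|\le C_U\varepsilon$. As $\varepsilon$ is arbitrary, Proposition~\ref{prop:ident} gives the first statement.

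The second statement uses Theorem~\ref{thm:main}, which is proved independently below. Theorem~\ref{thm:rsw} is uniform in $N$, so the maps $\varphi_{\T_{1,N}}$ have bounded distortion. Let $\varphi$ be a limit point. Letting $\delta$ go to $0$ fast enough along the corresponding subsequence, we see that $\varphi$ and $\varphi_\infty$ give the same value of $\mathfrak f$ to every marked domain. Then $\varphi\circ\varphi_\infty^{-1}$ preserves the moduli of all quadrilaterals. It is therefore conformal, and $\varphi=\varphi_\infty$.
\end{proof}

\section{Periodic triangulations}\label{sec:per}

\subsection{Framework of the proof}
For a fixed lattice, $q_t(\varphi)$ is not small, and we need cancellations in \eqref{eq:contour}. By \eqref{eq:grad}, these concern sums of periodic weights along large rims. We will show that, for weights in a complex hyperplane, small rims carry all the mass in Proposition~\ref{prop:orth}, so that none is left for large ones.

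The hyperplane is found on a cylinder. There, the sum along a large contractible rim is negligible, and the sum along a non-contractible rim is, to leading order, a fixed vector up to sign. Both facts follow from a conservation law: the total over all large rims is almost unaffected by resampling.

\subsection{Setup and notation}
After a linear change of coordinates, $\T$ is invariant under $\Z^2$. Constants may now depend on $\T$. Let $d$ be the number of faces modulo $\Z^2$, and label the faces periodically. If an oriented edge $e$ is the side $m_j$ of the triangle $t$ on its right, let $x(e)\in\C^d$ be $\tau^j$ times the basis vector indexed by the class of $t$. For a circuit $P$, put
\[
 X(P)=\sum_{e\in P}x(e).
\]
Let $X(P;Q)$ be the same sum, restricted to the edges whose right triangle has its center in $Q$. We identify $g\in\C^d$ with a periodic function on faces. Then $g\cdot X(P)=\sum_tg_tZ_t(P)$ for every rim $P$, where the dot product is bilinear.

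For large $n$, let $\T_n$ be the quotient of $\T$ by the translation $(0,n)$. It is a triangulation of a cylinder. By Theorem~\ref{thm:rsw} and the Harris inequality, a band of width $n/4$ contains a non-contractible circuit of a given color with probability at least $c$. Hence
\begin{equation}\label{eq:exp}
 \text{a given stretch of length $kn$ is crossed with probability at most }Ce^{-ck}.
\end{equation}

Rims are defined on $\T$ and $\T_n$ as before. They are determined by their clusters, which are finite. Closing large finite pieces into spheres by cones, and using bounded convergence, we see that Lemma~\ref{lem:rims} and Proposition~\ref{prop:orth} hold on both graphs. In particular,
\begin{equation}\label{eq:bessel}
 \E\sum_{P\text{ rim}}|X(P;Q)|^2=\tfrac34\,\#\{t:\text{the center of $t$ is in }Q\}.
\end{equation}
Let $\pi(P)$ and $\pi_n(P)$ be the probabilities that $P$ is a black rim of $\T$ and of $\T_n$. A circuit of $\T_n$ is \emph{big} if its diameter exceeds $n/10$. It is \emph{based} if its smallest abscissa lies in $[0,n)$. Circuits that are not big are identified with circuits of the plane.

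\subsection{Closed rims}
With sums over the circuits of $\T$ modulo $\Z^2$, define
\[
 B_S(g)=2\sum_{\diam P\le S}\pi(P)\,|g\cdot X(P)|^2,\qquad
 \beta(S)=\sum_{\diam P>S}\pi(P)\,|X(P)|^2 .
\]
The factor $2$ accounts for the white rims. Apply \eqref{eq:bessel} to a large square, and keep only the rims that it contains. This shows that $\beta(0)<\infty$, and therefore
\begin{equation}\label{eq:tail}
 \beta(S)\to0\quad\text{as }S\to\infty .
\end{equation}
Let $s\ge s_0$. By (R3) and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:closed}
 \sum_{\substack{P\cap\Lambda_s(x)\neq\emptyset\\ s/2<\diam P\le s}}\pi(P)\,|X(P)|\le Cs\sqrt{\beta(s/2)} .
\end{equation}
Moreover, if $P\subset\Lambda_s(x)$ has a vertex strictly on its right, then
\begin{equation}\label{eq:compare}
 \PP\big(P\text{ is black and has no bypass in }\Lambda_{2s}(x)\big)\le C\pi(P).
\end{equation}
This is clear if the right side of $P$ is bounded. Otherwise, the Harris inequality and (R1) let us add a white circuit in $\Lambda_{2s}(x)\setminus\Lambda_s(x)$, which rules out all other bypasses. In particular, $\pi_n(P)\le C\pi(P)$ when $P$ is not big. Also, (R1) shows that $\pi_n(P)\to\pi(P)$ for each fixed $P$.

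\subsection{A conservation law}

\begin{lemma}\label{lem:cons}
Fix $K$. Let $\omega$ be percolation on $\T_n$, and obtain $\omega'$ by resampling the vertices whose abscissa is in $[-Kn,Kn]$. Let $\Delta$ be the sum of $X$ over the big black rims of $\omega$, minus the same sum for $\omega'$, after cancelling the common rims. Then $\Delta/n\to0$ in probability.
\end{lemma}

\begin{proof}
Cut the resampled region into a bounded number of pieces, each contained in a square of side $n/100$, and resample them one at a time. It is then enough to treat the case where a single piece $\sigma$ is resampled. We compare this with the same operation in the plane. In both settings, write $[\,\cdot\,]$ for the value in $\omega$ minus the value in $\omega'$.

Fix a small $\varepsilon>0$. A circuit of diameter at most $\varepsilon n$ is a \emph{local rim} if it satisfies the definition of a black rim when only the bypasses staying within distance $n/100$ of it are considered. It is \emph{false} if it is a local rim but not a rim. Each exposed black edge lies on exactly one black rim, so
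\begin{equation}\label{eq:split}
 \Big[\sum_{\substack{\text{black rims}\\ \diam>\varepsilon n}}X\Big]
 =\Big[\sum_{\substack{e\text{ exposed,}\\ \text{black}}}x(e)-\sum_{\text{local rims}}X\Big]
 +\Big[\sum_{\text{false}}X\Big].
\end{equation}
The first bracket on the right depends only on the colors in a square of side $n/5$ around $\sigma$. \emph{It therefore has the same law on the cylinder and in the plane.}

A circuit contributes to \eqref{eq:split} only if its cluster meets $\sigma$ or is adjacent to it. Let $\theta>0$. By (R1) and \eqref{eq:exp}, there is $K'$ such that, with probability at least $1-\theta$, all these clusters lie in the $K'n$-neighborhood $V$ of $\sigma$.

We now bound the false rims in $V$. Let $s\le2\varepsilon n$ be dyadic, and cover $V$ by $O((K'n/s)^2)$ squares $\Lambda_s(x)$ with $x\in\Z^2$. Suppose that $P$ is false, meets $\Lambda_s(x)$, and has diameter in $(s/2,s]$; at the smallest scale $s\asymp s_0$ we include all smaller diameters. Then $P$ is black and has no bypass in $\Lambda_{4s}(x)$.

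On the other hand, $P$ has a bypass that goes to distance $n/100$. The two ends of this bypass cross the annulus $\Lambda_{n/200}(x)\setminus\Lambda_{5s}(x)$. No black path in the annulus joins these two crossings, since it would give a bypass close to $P$. So the annulus is crossed by four arms of alternating colors. This event is independent of the colors in $\Lambda_{4s}(x)$, and by Lemma~\ref{lem:four} its probability is at most $C(s/n)^{1+\eta/2}$. Using \eqref{eq:compare} and \eqref{eq:closed}, we obtain in both settings
\[
 \E\sum_{\text{false }P\subset V}|X(P)|\le C_{K'}\sum_s\Big(\frac ns\Big)^2\,s\,\Big(\frac sn\Big)^{1+\eta/2}\le C_{K'}\,\varepsilon^{\eta/2}\,n .
\]

In the plane, \eqref{eq:tail} and \eqref{eq:closed} show that the sum of $|X|$ over the black rims in $V$ of diameter larger than $\varepsilon n$ has expectation $o(n)$. So the left side of \eqref{eq:split} is negligible there. Consequently, the first bracket on the right, divided by $n$, tends to $0$ in probability when $n\to\infty$ and then $\varepsilon\to0$. The same then holds on the cylinder, first for this bracket and then for the left side of \eqref{eq:split}.

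Finally, on the cylinder, that left side differs from $\Delta$ by rims of diameter in $(\varepsilon n,n/10]$. Those in $V$ contribute $o(n)$, by \eqref{eq:tail}, \eqref{eq:closed} and \eqref{eq:compare}.
\end{proof}

\subsection{Isolating a rim}
Say that a black rim $P$ is \emph{$\ell$-isolated} in a region $V$ if $V$ contains no white path of diameter at least $\ell$ on the left of $P$, and no black path of diameter at least $\ell$ strictly on its right. We will use two facts.
\begin{itemize}
\item[(I1)] If $\ell\ge s_0$ and $V$ is covered by $A$ squares of side $\ell$, then, given that $P$ is a black rim, it is $\ell$-isolated in $V$ with probability at least $c(A)>0$.
\item[(I2)] Let $P$ be $\ell$-isolated in $V$, and let $e$ be an exposed black edge. Assume that, within $V$, the apex of $e$ starts a white path of diameter at least $\ell$, and that $e$ extends to a simple black path by a piece of diameter at least $\ell$ at each end. Then $e$ is an edge of $P$.
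\end{itemize}
For (I1), the conditioning does not affect the left side of $P$, and on the right side it is a decreasing event. So (R2) and the Harris inequality apply.

For (I2), the apex must be on the right of $P$. If $e$ were not an edge of $P$, it would therefore lie on its right. Each of the two black pieces would then have to meet $P$, and together they would give a bypass.

Our first application is a moment bound slightly better than \eqref{eq:bessel}.

\begin{lemma}\label{lem:moment}
There is $\gamma>0$ such that, for every square $Q$ of side $n/10$ in the cylinder and every $y\ge1$,
\[
 \sum_{P\text{ big}}\pi_n(P)\,\one\{|X(P;Q)|\ge yn\}\le Cy^{-2-\gamma}.
\]
\end{lemma}

\begin{proof}
Since $|X(P;Q)|\le Cn^2$, we may assume that $y\le Cn$. Cut $Q$ into $O(\varepsilon^{-2})$ squares $\sigma$ of side $s=\varepsilon n$, where $\varepsilon\asymp y^{-1/8}$ and $\varepsilon\le10^{-3}$. Let $D_\sigma$ be a polygon approximating the concentric square of side $3s$. Close it into a sphere by one black vertex $*$ joined to its whole boundary, and put
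\[
 W_\sigma=\Big|\sum_{P'\ni *}X(P';\sigma)\Big|,
\]
where the sum is over the black rims of this sphere that pass through $*$. This variable depends only on the colors in $D_\sigma$. Conditioning on the color of $*$ costs a factor $2$ in \eqref{eq:bessel}. With (R3) and H\"older's inequality, this gives
\begin{equation}\label{eq:Wp}
 \E W_\sigma^p\le C_ps^p\qquad\text{for }1\le p<2 .
\end{equation}

Let $P$ be a big black rim of the cylinder that enters $\sigma$ and is $(s/10)$-isolated in $D_\sigma$. We claim that the edges counted in $W_\sigma$ are exactly those counted in $X(P;\sigma)$. An edge counted in $W_\sigma$ satisfies the hypotheses of (I2), by Lemma~\ref{lem:rims}, so it is an edge of $P$. Conversely, let $e$ be counted in $X(P;\sigma)$. The arc of $P$ through $e$ closes up through $*$, so $e$ and $*$ lie in one black block of the sphere. The apex of $e$ is joined by a white path to $\partial D_\sigma$, hence to a neighbor of $*$. So the face of this block on the right of $e$ has $*$ on its boundary. This proves the claim.

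In particular $|X(P;\sigma)|=W_\sigma$, and at most one isolated big rim has $X(P;\sigma)\ne0$. Such a rim also provides a black arm from $D_\sigma$ to distance $n/25$, which is an event independent of $W_\sigma$. By (I1), (R1) and \eqref{eq:Wp}, for $z>0$,
\[
 \sum_{P\text{ big}}\pi_n(P)\,\one\{|X(P;\sigma)|\ge z\}\le C\varepsilon^\eta(s/z)^p .
\]
If $D_\sigma$ and $D_{\sigma'}$ are disjoint, isolating $P$ in both gives in the same way
\[
 \sum_{P\text{ big}}\pi_n(P)\,\one\{|X(P;\sigma)|\ge z,\ |X(P;\sigma')|\ge z\}\le C(s/z)^{2p}.
\]

If $|X(P;Q)|\ge yn$, then either one square contributes at least $cyn$, or two squares with disjoint polygons each contribute at least $cy\varepsilon^2n$. The sum in the statement is therefore at most
\[
 C\varepsilon^{p-2+\eta}y^{-p}+C\varepsilon^{-4}(y\varepsilon)^{-2p}.
\]
For $p=2-\eta/16$, both terms are $O(y^{-2-\eta/20})$.
\end{proof}

\subsection{Big rims on the cylinder}

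\begin{proposition}\label{prop:hyper}
There is $\xi\in\C^d$ such that $\lim_{S\to\infty}B_S(g)\ge\frac34|g|^2$ whenever $g\cdot\xi=0$.
\end{proposition}

\begin{proof}
Let $\nu_n$ be the measure that gives mass $\pi_n(P)$ to each big based circuit $P$. Call \emph{width} the extent of a circuit along the cylinder. By (R3) and \eqref{eq:exp},
\begin{equation}\label{eq:width}
 \nu_n(\text{width}\ge kn)\le Ce^{-ck}\qquad(k\ge0).
\end{equation}
A based circuit of width at most $kn$ is covered by $O(k+1)$ fixed squares of side $n/10$. Taking $k$ of order $\log y$ and using Lemma~\ref{lem:moment}, we get $\nu_n(|X|\ge yn)\le Cy^{-2-\gamma/2}$. So $|X/n|^2$ is uniformly integrable under the measures $\nu_n$.

\smallskip
\emph{Step 1: isolation.} Fix $K$. We call \emph{picture} a set $\mathcal P$ of one of the following two kinds:
\begin{itemize}
\item one big, based, contractible circuit of width at most $Kn$;
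\item two non-contractible circuits of width at most $Kn$, the first with smallest abscissa in $[-(K+2)n,-(K+1)n)$ and with the end $-\infty$ on its right, the second based and with the end $+\infty$ on its right.
\end{itemize}
Call the right sides of the circuits the \emph{white zone}, and the rest of their complement the \emph{black zone}. The two ends of the cylinder lie in zones of the same color, which we call the \emph{outer color}.

Let $W_i$ be the part of the cylinder with abscissa in $[-(K+2+i)n,(K+2+i)n]$. Obtain $\omega'$ from $\omega$ by resampling $W_0$. Let $E_{\mathcal P}$ be the event that the following hold, where \emph{long} means of diameter at least $n/100$:
\begin{itemize}
\item the circuits of $\mathcal P$ are black rims of $\omega$;
\item in $\omega$, within $W_2$, neither zone contains a long path of the opposite color;
\item in $\omega'$, within $W_2$, there is no long path of the color opposite to the outer color.
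\end{itemize}
Given that the circuits are black, every one of these conditions is monotone in the same direction in each independent variable. They favor the color of the zone for the variables of $\omega$, and the outer color for the resampled variables. The right sides of two circuits in a picture are disjoint. So, as in (I1),
\[
 \PP(E_{\mathcal P})\ge c_K\prod_{P\in\mathcal P}\pi_n(P).
\]

Every edge of a big black rim extends by long black pieces at both ends, and its apex starts a long white path. On $E_{\mathcal P}$, the proof of (I2) thus shows that the big black rims of $\omega$ that meet $W_1$ are exactly the circuits of $\mathcal P$, and that $\omega'$ has none. No loop crosses $W_1\setminus W_0$, since a crossing loop is bordered by long paths of both colors. By Lemma~\ref{lem:rims}, the rims that avoid $W_1$ are then the same in $\omega$ and $\omega'$.

The events $E_{\mathcal P}$ are therefore disjoint, and $\Delta=\sum_{P\in\mathcal P}X(P)$ on $E_{\mathcal P}$. By Lemma~\ref{lem:cons}, for every $\theta>0$,
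\begin{equation}\label{eq:pictures}
 \sum_{\mathcal P}\ \prod_{P\in\mathcal P}\pi_n(P)\ \one\Big\{\Big|\sum_{P\in\mathcal P}X(P)\Big|>\theta n\Big\}\le c_K^{-1}\,\PP(|\Delta|>\theta n)\longrightarrow0 .
\end{equation}

\smallskip
\emph{Step 2: the vector $\xi$.} Split $\nu_n$ into three parts: contractible circuits, and non-contractible ones with $+\infty$ or $-\infty$ on their right. Along a subsequence, the images of these parts under $X/n$ converge weakly to finite measures $\mu^0,\mu^+,\mu^-$ on $\C^d$.

The measures $\mu^\pm$ are nonzero. Indeed, with probability at least $c$, three consecutive bands in $[0,n)$ contain non-contractible circuits that are white, black and white. The block of the black circuit then has one rim of each orientation.

By \eqref{eq:pictures}, \eqref{eq:width} and translation invariance, $\mu^0$ is carried by $\{0\}$, and $\mu^+\otimes\mu^-$ is carried by $\{(v,v'):v+v'=0\}$. Hence $\mu^+$ and $\mu^-$ are point masses, at opposite points $\xi$ and $-\xi$. If $g\cdot\xi=0$, uniform integrability gives, along the subsequence,
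\begin{equation}\label{eq:bigsmall}
 \int|g\cdot X|^2\,d\nu_n=o(n^2).
\end{equation}

\smallskip
\emph{Step 3: comparison of masses.} Apply Proposition~\ref{prop:orth} on $\T_n$ to the sum of $g_tZ_t$ over a stretch of length $kn$. Divide by $k$, and let $k\to\infty$ with $n$ fixed. By \eqref{eq:exp}, the rims that meet the two ends of the stretch make a bounded contribution. We obtain
\[
 \tfrac34|g|^2n^2=2\sum_{P\text{ based}}\pi_n(P)\,|g\cdot X(P)|^2 .
\]
Fix $S$. The circuits of diameter at most $S$ contribute $(B_S(g)+o(1))n^2$. Those of diameter in $(S,n/10]$ contribute at most $C|g|^2\beta(S)n^2$, by \eqref{eq:compare}. The big ones contribute $o(n^2)$, by \eqref{eq:bigsmall}. So $\frac34|g|^2\le B_S(g)+C|g|^2\beta(S)$, and we conclude by \eqref{eq:tail}.
\end{proof}

\subsection{Concluding the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $\varphi(z)=\alpha z+\alpha'\bar z$, the function $q(\varphi)=(q_t(\varphi))_t$ is periodic, and it is complex-linear in $(\alpha,\alpha')\in\C^2$. We can therefore choose $\varphi\ne0$ such that $g=\overline{q(\varphi)}$ satisfies $g\cdot\xi=0$. We check \eqref{eq:morera} for this $\varphi$.

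Let $D_\delta$ be polygons of $\delta\T$ that approximate a marked domain $\Omega$, and let $U\Subset\Omega$ be a convex polygon of area $|U|$. Let $U_\delta$ be the union of the faces contained in $U$. On the sphere $\widehat D_\delta$, put $Y=\sum_{t\subset U_\delta}g_tZ_t$. By \eqref{eq:grad} and \eqref{eq:contour},
\[
 \oint_{\partial U_\delta}H\,d\varphi=\frac{4i\delta}{\sqrt3}\,\langle\overline Y,Z_\infty\rangle .
\]
Proposition~\ref{prop:orth} gives $\langle Y,Y\rangle=(\frac34|g|^2+o(1))|U|\delta^{-2}$.

Fix $S$, and consider the rims of diameter at most $S\delta$ that lie in the interior of $U_\delta$. By (R1), the probability that such a circuit is a black rim of $\widehat D_\delta$ converges uniformly to $\pi(P)$. So these rims contribute $(B_S(g)+o(1))|U|\delta^{-2}$ to $\langle Y,Y\rangle$. The function $Z_\infty$ vanishes on them. Applying the Cauchy--Schwarz inequality to the other rims, we get
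\[
 \limsup_{\delta\to0}\Big|\oint_{\partial U_\delta}H\,d\varphi\Big|^2\le4|U|\Big(\tfrac34|g|^2-B_S(g)\Big).
\]
Let $S\to\infty$. By Proposition~\ref{prop:hyper} and \eqref{eq:riemann}, we obtain \eqref{eq:morera}.

Proposition~\ref{prop:ident} now shows that $\varphi$ is an orientation-preserving isomorphism, and that Cardy's formula holds in this coordinate. If it also holds in the coordinate $\varphi'$, then $\varphi'\circ\varphi^{-1}$ preserves the moduli of all quadrilaterals, so it is a complex multiplication. This gives uniqueness.
\end{proof}

\section{Concluding remarks}\label{sec:rem}

If $\T$ is invariant under a rotation $R$ of order at least $3$, then uniqueness shows that $\varphi_\T\circ R$ is a complex multiple of $\varphi_\T$. This forces $\varphi_\T$ to be the identity. For example, Cardy's formula holds with no change of coordinates on the centered square lattice.

In general, our construction of $\varphi_\T$ is not explicit. Theorem~\ref{thm:meso} says that welding equilateral triangles gives the right coordinate in the limit of fine subdivisions. We do not decide whether it does so for $\T$ itself. The proof also gives no rate of convergence, because \eqref{eq:tail} is not quantitative.

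We have only treated crossing probabilities. RSW estimates and Cardy's formula are the usual inputs for the convergence of interfaces to $\mathrm{SLE}_6$, but we have not written out that step. Finally, Proposition~\ref{prop:orth} is specific to triangulations with parameter $1/2$, so the method says nothing about site-percolation on $\Z^2$, for instance.

\appendix
\section{Four arms}

The following estimate is due to Garban \cite[Appendix B]{SS} for bond percolation on $\Z^2$. The idea of using the number of crossing clusters is that of van den Berg and Nolin \cite{BN}. We include a proof because our lattices have no symmetry. The setting is that of Section~\ref{sec:per}.

\begin{lemma}\label{lem:four}
Let $s_0\le s\le S$ and $x\in\Z^2$. The probability $\alpha$ that four arms of alternating colors cross $\Lambda_S(x)\setminus\Lambda_s(x)$ is at most $C(s/S)^{1+\eta/2}$.
\end{lemma}

\begin{proof}
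We may assume that $S/s$ is large. Let $D$ be a polygon approximating $\Lambda_{S/2}(0)$. Let $\mathcal N$ be the number of black clusters of $D$ that meet both $\partial D$ and $\Lambda_{S/4}(0)$. By (R1) and the BK inequality, $\E\mathcal N^2\le C$. Choose $m\asymp(S/s)^2$ points $x_i\in\Z^2$ such that the squares $\sigma_i=\Lambda_{2s}(x_i)$ lie in $\Lambda_{S/8}(0)$ and are pairwise non-adjacent. Turning vertices of $\sigma_i$ black cannot increase $\mathcal N$.

Suppose that four alternating arms join $\Lambda_s(x_i)$ to $\partial D$. By planarity, the two black arms and the two white arms cannot both be connected in $D$. By color symmetry, with probability at least $\alpha/2$, two distinct black clusters of $D$ join $\Lambda_s(x_i)$ to $\partial D$.

Let $O_i$ be the event that a black circuit in $\sigma_i$ surrounds $\Lambda_s(x_i)$. By the Harris inequality and Strassen's theorem, we can pass from $\PP$ to $\PP(\,\cdot\mid O_i)$ by turning some vertices of $\sigma_i$ black. This merges the two clusters, so $\E\mathcal N-\E[\mathcal N\mid O_i]\ge\alpha/2$. With $C_i=\PP(O_i)-\one_{O_i}$, we get $\E[\mathcal NC_i]\ge c\alpha$.

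Let $Y_i$ be the indicator that a black path avoiding $\sigma_i$ joins $\partial D$ to a neighbor of $\sigma_i$. It is independent of the colors in $\sigma_i$, and $\E Y_i\le C(s/S)^\eta$. When $Y_i=0$, the value of $\mathcal N$ does not depend on these colors. Hence $\E[\mathcal NC_i]=\E[\mathcal NC_iY_i]$.

The variables $C_iY_i$ are orthogonal. Indeed, let $i\ne j$, and let $Y_i'$ be defined like $Y_i$ but with a path that also avoids $\sigma_j$. Then $Y_iY_j=Y_i'Y_j+(1-Y_i')Y_i$. The first term does not depend on $\sigma_j$, and the second does not depend on $\sigma_i$, so $\E[C_iC_jY_iY_j]=0$. Finally, by the Cauchy--Schwarz inequality,
\[
 cm\alpha\le\E\Big[\mathcal N\sum_iC_iY_i\Big]\le C\sqrt m\,(s/S)^{\eta/2}.\qedhere
\]
\end{proof}

\end{document}
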